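\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\calo}{\mathcal O}
\newcommand{\call}{\mathcal L}
\newcommand{\cals}{\mathcal S}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\vep}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[$\calo$-operators and Fourier--Schur transference]{Extended $\calo$-operators and the failure of Fourier--Schur transference}
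\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that a Herz--Schur multiplier which is completely bounded on all Schatten classes $\cals_p$, $1<p<\infty$, can have a Fourier multiplier which is unbounded on $L_p$ for every $p\neq2$. Thus the transference theorem of Neuwirth--Ricard and Caspers--de la Salle does not extend to nonamenable groups. It fails for every discrete group with a nonabelian free subgroup, for the Lie group $\SL_2(\RR)$ and for a torsion group. The basic example is the sign of a matrix entry, whose Schur multiplier is an extended $\calo$-operator.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A bounded function on a group gives rise to two operators. The first is a Fourier multiplier, which acts on the noncommutative $L_p$-spaces of the group von Neumann algebra. The second is a Herz--Schur multiplier, which acts entrywise on matrices indexed by the group. Bo\.zejko and Fendler~\cite{BF1} proved that their completely bounded norms agree when $p=\infty$. For finite $p$ the same was proved for amenable groups in~\cite{NR,CS}. The passage between the two operators has become a basic tool in noncommutative harmonic analysis~\cite{LS,PRS,PST}, but it has not been known whether amenability is needed.

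We show that amenability cannot be dropped. Our Schur multiplier can be viewed as an extended $\calo$-operator of Bai, Guo and Ni~\cite{BGN}. This is a linear map which satisfies a Rota--Baxter type identity relative to two auxiliary data, a bimodule and a modification. Such an identity gives $L_p$-estimates for the map. The map can be invariant under a group although the auxiliary data are not, and then nothing carries the estimates over to the group algebra. We exhibit a case in which they do fail there.

\smallskip

{\bf Notations: } Groups are locally compact and unimodular, and $\FF_2$ is the free group on $x,y$. For $1<p<\infty$ we put $p'=p/(p-1)$ and $p^*=\max(p,p')$. We use $\sgn 0=0$. The relation $A\lesssim B$ means $A\le CB$ for a constant $C$ that depends at most on the exponents involved, and $A\asymp B$ means $A\lesssim B\lesssim A$.

\subsection{Fourier multipliers and Schur multipliers}

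We begin with the problem and what is known about it. Let $\lambda$ be the left regular representation of $G$ and let $\call G$ be the von Neumann algebra that it generates, with the Plancherel trace $\tau$. The norm of $L_p(\call G)$ is $\|z\|_p=\tau(|z|^p)^{1/p}$, and $f\mapsto\lambda(f)$ extends to a unitary map from $L_2(G)$ onto $L_2(\call G)$.

\begin{defn}
Let $m\in L_\infty(G)$ and $1\le p\le\infty$.
\begin{enumerate}
\item The {\bf Fourier multiplier} $T_m$ is defined on $L_2(\call G)$ by $T_m\lambda(f)=\lambda(mf)$. Let $\|T_m\|_p\in[0,\infty]$ be the least $C$ such that $\|T_mz\|_p\le C\|z\|_p$ for all $z\in L_2\cap L_p$.
\item The {\bf Herz--Schur multiplier} $S_m$ multiplies the kernel of a Hilbert--Schmidt operator on $L_2(G)$ by $m(gh^{-1})$. Its norm $\|S_m\|_p$ is defined in the same way from the Schatten class $\cals_p$.
\item The {\bf completely bounded norms} $\|T_m\|_{\cb,p}$ and $\|S_m\|_{\cb,p}$ are the suprema over $d$ of these norms when coefficients in $M_d(\CC)$, with its trace, are allowed.
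\end{enumerate}
\end{defn}

\begin{theorem}\label{thm:NR}
{\bf (Neuwirth--Ricard~\cite{NR})} Let $G$ be a discrete group. Then $\|S_m\|_{\cb,p}\le\|T_m\|_{\cb,p}$ for all $m$ and $p$. Equality holds if $G$ is amenable.
\end{theorem}

Caspers and de la Salle~\cite{CS} extended this theorem to locally compact groups. The {\bf transference problem} asks whether the equality, or an equivalence of the two norms, holds without amenability when $p\ne1,2,\infty$. It is shown in~\cite{CS} that, for discrete groups and even $p>2$, the intertwining embedding used in the proof exists only in the amenable case. This rules out the method and leaves the statement open. In the positive direction, versions for symbols with small support were obtained by Parcet, Ricard and de la Salle~\cite{PRS} and by Parcet, de la Salle and Tablate~\cite{PST}. To our knowledge, no example was known in which the two norms differ.

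We will refute the following weak form of the statement, which does not even ask that $T_m$ be completely bounded.

\begin{defn}
A group $G$ {\bf has transference at $p$} if $\|S_m\|_{\cb,p}<\infty$ implies $\|T_m\|_p<\infty$ for all $m\in L_\infty(G)$.
\end{defn}

\subsection{The sign of a matrix entry}

On $\SL_2(\RR)$ and its subgroups consider the function
\begin{equation}\label{eq:sigma}
\sigma(g)=\sgn c(g),\qquad g=\begin{pmatrix}a(g)&b(g)\\ c(g)&d(g)\end{pmatrix}.
\end{equation}

\begin{theorem}\label{thm:sign}
Let $G$ be either the Lie group $\SL_2(\RR)$, or any subgroup of it equipped with the discrete topology. Let $1<p<\infty$ and $p\ne2$.
\begin{enumerate}
\item\label{it:schur} We have $\|S_\sigma\|_{\cb,p}\le 3p^*$.
\item\label{it:fourier} The multiplier $T_\sigma$ is bounded on $L_p(\call G)$ if and only if $G$ is amenable. In particular it is unbounded for $G=\SL_2(\ZZ)$ and for $G=\SL_2(\RR)$.
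\end{enumerate}
\end{theorem}

The symbol $\sigma$ is not new. It appears in the classification of idempotent multipliers in~\cite{PST} as the Hilbert transform of $\SL_2(\RR)$. It is shown there to be a completely bounded Fourier multiplier locally, and its global boundedness is left open. Theorem~\ref{thm:sign} answers that question in the negative. By contrast, Cotlar type identities on the group algebra itself have given many bounded Hilbert transforms on nonamenable groups~\cite{MR,GPX,LX}, among them the one with symbol $\sgn(ac+bd)$ on $\mathrm{PSL}_2(\ZZ)$.

For the transference problem we obtain the following.

\begin{theorem}\label{thm:main}
Transference fails at every $p\in(1,\infty)\setminus\{2\}$ for
\begin{enumerate}
\item\label{it:free} every discrete group that contains $\FF_2$;
\item\label{it:lie} the Lie group $\SL_2(\RR)$;
\item\label{it:torsion} some countable torsion group.
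\end{enumerate}
\end{theorem}

In Items~(\ref{it:free}) and (\ref{it:lie}) the indicator function of a single set is a counterexample for all $p$ at once. For discrete linear groups it follows that transference is equivalent to amenability (Corollary~\ref{co:linear}). We do not prove this equivalence for arbitrary groups.

\subsection{Layout of the paper}

Section~\ref{sec:oop} attaches an extended $\calo$-operator to a family of plane vectors and derives Theorem~\ref{thm:sign}(\ref{it:schur}). Theorem~\ref{thm:sign}(\ref{it:fourier}) is proved for discrete groups in Section~\ref{sec:discrete} and for the Lie group in Section~\ref{sec:lie}. Section~\ref{sec:trans} deduces Theorem~\ref{thm:main}.

\section{Extended $\calo$-operators and Schur multipliers}\label{sec:oop}

We construct the operator in Section~\ref{ss:oop} and estimate it in Section~\ref{ss:est}. The estimate is a form of Matsaev's theorem on triangular truncation, and the doubling argument that proves it is due to Cotlar~\cite{Co} and Gohberg--Krein~\cite{GK}. We do not need best constants, for which see~\cite{NR,Lo}.

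\subsection{The extended $\calo$-operator of a family of vectors}\label{ss:oop}

We use the following case of the definition in~\cite{BGN}.

\begin{defn}
Let $A$ be an associative algebra and let $(V,\ell,r)$ be an $A$-bimodule. Let $\beta:V\to A$ be a bimodule homomorphism which is {\bf balanced}, that is, $\ell(\beta(u))v=u\,r(\beta(v))$ for $u,v\in V$. For a linear map $\alpha:V\to A$ put
$$u\ast_\alpha v=\ell(\alpha(u))v+u\,r(\alpha(v)).$$
Then $\alpha$ is an {\bf extended $\calo$-operator with modification $\beta$ of mass $\kappa$} if
\begin{equation}\label{eq:oop}
\alpha(u)\alpha(v)-\alpha(u\ast_\alpha v)=\kappa\,\beta(u)\beta(v),\quad\forall\,u,v\in V.
\end{equation}
\end{defn}

Let $\xi_1,\dots,\xi_n,\omega\in\RR^2$ be pairwise linearly independent, where $n\ge2$. Put
$$s_{ij}=\sgn\det(\xi_i,\xi_j)\ \ (i\ne j),\qquad s_{ii}=1,\qquad \vep_i=\sgn\det(\xi_i,\omega).$$
Let $A$ be the algebra of $n\times n$ matrices with entries in $M_d(\CC)$, and define
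$$\alpha(u)=(s_{ij}u_{ij}),\qquad\beta(u)=(\vep_i\vep_ju_{ij}),\qquad u\in A.$$
The map $\beta$ is conjugation by a self-adjoint unitary matrix. Let $V$ be the space $A$ with the actions $\ell(a)u=\beta(a)u$ and $u\,r(a)=u\beta(a)$.

\begin{prop}\label{pp:oop}
The map $\alpha:V\to A$ is an extended $\calo$-operator with modification $\beta$ of mass $-1$.
\end{prop}

\begin{proof}
Since $\beta$ is an automorphism of $A$ with $\beta^2=\mathrm{id}$, it is a bimodule homomorphism from $V$ to $A$, and $\ell(\beta(u))v=uv=u\,r(\beta(v))$.

Choose positively oriented coordinates in which $\omega=(0,1)$. Then $\xi_i$ is a positive multiple of $\vep_i(1,t_i)$, with distinct real numbers $t_i$. Hence $h_{ij}:=\vep_i\vep_js_{ij}$ equals $1$ if $t_i\le t_j$ and $-1$ otherwise. We have
$$h_{ij}h_{jk}-h_{ik}(h_{ij}+h_{jk})=-1.$$
This is clear if $h_{ij}=-h_{jk}$, and otherwise $h_{ij}=h_{jk}=h_{ik}$ by transitivity. Moreover,
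\begin{equation}\label{eq:star}
(u\ast_\alpha v)_{ik}=\sum_j(h_{ij}+h_{jk})u_{ij}v_{jk}.
\end{equation}
So on the left hand side of Eq.~(\ref{eq:oop}) the coefficient of $u_{ij}v_{jk}$ in the entry $(i,k)$ is
$$s_{ij}s_{jk}-s_{ik}(h_{ij}+h_{jk})=\vep_i\vep_k\big(h_{ij}h_{jk}-h_{ik}(h_{ij}+h_{jk})\big)=-\vep_i\vep_k.$$
This is also its coefficient in $-\beta(u)\beta(v)$.
\end{proof}

\begin{remark}
Applying an element of $\SL_2(\RR)$ to all the $\xi_i$ does not change $\alpha$. It does change $\beta$ and $V$ in general, since they depend on $\omega$. This is the asymmetry mentioned in the introduction.
\end{remark}

\subsection{Estimates in the Schatten classes}\label{ss:est}

We keep the above notation. Let $Eu$ be the block diagonal part of $u\in A$ and put
$$\alpha_0(u)=\alpha(u-Eu)=\big(\sgn\det(\xi_i,\xi_j)\,u_{ij}\big).$$

\begin{lemma}\label{le:finite}
For $1<p<\infty$ and $u\in A$ we have $\|\alpha_0(u)\|_p\le3p^*\|u\|_p$.
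\end{lemma}

\begin{proof}
Let $V_0$ be the real space of Hermitian $u$ with $Eu=0$, and let $C_p$ be the norm of $\alpha|_{V_0}$ for the $\cals_p$-norms. Then $C_2=1$. For $u\in V_0$ the matrices $\alpha(u)$ and $u\ast_\alpha u$ are skew-Hermitian. By Eq.~(\ref{eq:star}) we have $E(u\ast_\alpha u)=0$, so that $u\ast_\alpha u\in iV_0$. Proposition~\ref{pp:oop} and H\"older's inequality give
$$\|\alpha(u)\|_{2p}^2=\|\alpha(u\ast_\alpha u)-\beta(u)^2\|_p\le2C_p\|\alpha(u)\|_{2p}\|u\|_{2p}+\|u\|_{2p}^2.$$
Thus $C_{2p}\le C_p+(1+C_p^2)^{1/2}$. By induction, $C_p\le\cot(\pi/2p)\le2p/\pi$ for $p=2,4,8,\dots$, and this holds for every $d$.

Now let $u\in A$ be arbitrary and put $v=u-Eu$, so that $\|v\|_p\le2\|u\|_p$. Regard $\left(\begin{smallmatrix}0&v\\ v^*&0\end{smallmatrix}\right)$ as an $n\times n$ matrix over $M_{2d}(\CC)$. It is Hermitian with zero diagonal, and $\alpha$ sends it to $\left(\begin{smallmatrix}0&\alpha(v)\\ -\alpha(v)^*&0\end{smallmatrix}\right)$. Hence $\alpha_0$ has norm at most $4p/\pi$ for $p=2,4,8,\dots$. Interpolation between consecutive powers of $2$ gives the bound $8p/\pi<3p$ for all $p\ge2$. The case $p<2$ follows by duality, since $\alpha_0$ is self-adjoint on $\cals_2$.
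\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sign}(\ref{it:schur})]
Let $\theta(g)\in[0,2\pi)$ be the polar angle of the nonzero vector $(c(g),d(g))$. Since $c(gh^{-1})=c(g)d(h)-d(g)c(h)$, we have
$$\sigma(gh^{-1})=\sgn\sin(\theta(h)-\theta(g)).$$
Round $\theta$ down to a multiple $\theta_n$ of $\pi/n$, and let $S_n$ be the Schur multiplier with symbol $\sgn\sin(\theta_n(h)-\theta_n(g))$. These symbols converge to $\sigma(gh^{-1})$ at every point, including the points where $\theta(h)-\theta(g)\in\pi\ZZ$.

Reducing $\theta_n$ modulo $\pi$ only multiplies rows and columns of the symbol by signs, which does not affect the norm. After this reduction, $S_n$ is the map $\alpha_0$ for the unit vectors with angles $0,\pi/n,\dots,(n-1)\pi/n$, acting on block matrices for an orthogonal decomposition of $L_2(G)\otimes\CC^d$ into $n$ subspaces. By approximating these subspaces with finite dimensional ones, Lemma~\ref{le:finite} gives $\|S_n\|_{\cb,p}\le3p^*$.

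For $z\in\cals_2\cap\cals_p$ we have $S_nz\to S_\sigma z$ in $\cals_2$ by dominated convergence. The $\cals_p$-norm is lower semicontinuous for this convergence. So $\|S_\sigma z\|_p\le3p^*\|z\|_p$.
\end{proof}

\section{The Fourier multiplier on discrete groups}\label{sec:discrete}

In Section~\ref{ss:parity} we show that a parity function on $\FF_2$ is not a Fourier multiplier. In Section~\ref{ss:pingpong} we write this function as a product of two copies of $\sigma$.

If $m$ is real, then $T_m$ is self-adjoint on $L_2$ and so $\|T_m\|_p=\|T_m\|_{p'}$. Hence in this section and the next it is enough to consider $p>2$.

\subsection{The parity of the number of syllables}\label{ss:parity}

Every $g\ne1$ in $\FF_2$ is in a unique way a product $g=g_1\cdots g_n$ of {\bf syllables}, which are alternately nontrivial powers of $x$ and of $y$. Let $N(g)$ be the number of syllables that are powers of $y$, and define
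\begin{equation}\label{eq:mu}
\mu(g)=(-1)^{N(g)}\ \ (g\ne1),\qquad\mu(1)=0.
\end{equation}
We test $T_\mu$ on a commutative algebra of radial type, as Bo\.zejko and Fendler did for partial sums of Fourier series~\cite{BF2}.

The algebras $\call\langle x\rangle$ and $\call\langle y\rangle$ are copies of $L_\infty$ of the circle, and the roots $(1\pm\sqrt5)/2$ of $t^2=1+t$ have opposite signs. So there are self-adjoint $u\in\call\langle x\rangle$ and $v\in\call\langle y\rangle$ with
\begin{equation}\label{eq:uv}
u^2=1+u,\qquad v^2=1+v,\qquad\tau(u)=\tau(v)=0.
\end{equation}
Let $\chi_n=uvu\cdots+vuv\cdots$ be the sum of the two alternating products with $n$ factors, so that $\chi_0=2$. Put $w=u+v-1$ and $z_0=(1-\sqrt5)/2$.

\begin{lemma}\label{le:radial}
\begin{enumerate}
\item\label{it:r1} For $n\ge1$ we have $\tau(\chi_n)=0$ and $T_\mu\chi_{2n}=(-1)^n\chi_{2n}$.
\item\label{it:r2} We have $\chi_n=P_n(w)$ for polynomials $P_n$ which satisfy
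$$P_n(2\cos\theta)=2\cos n\theta+\frac{\sin n\theta}{\sin\theta},\qquad P_n(-\sqrt5)=2z_0^n.$$
\item\label{it:r3} The distribution of $w$ with respect to $\tau$ is the sum of an atom at $-\sqrt5$ and the image under $\theta\mapsto2\cos\theta$ of the measure
\begin{equation}\label{eq:density}
\frac1\pi\,\frac{4\sin^2\theta}{1+4\sin^2\theta}\,d\theta,\qquad0<\theta<\pi.
\end{equation}
\end{enumerate}
\end{lemma}

Item~(\ref{it:r3}) is a case of the well-known law of a sum of two free projections. We include the short computation.

\begin{proof}
(\ref{it:r1}) The Fej\'er means of $u$ and $v$ have no constant term, and they converge boundedly and strongly. Hence the Fourier coefficients of $\chi_n$ are supported on the words with exactly $n$ syllables. A word $g$ with $2n$ syllables has $N(g)=n$.

\smallskip\noindent
(\ref{it:r2}) By Eq.~(\ref{eq:uv}) we have $(u+v)\chi_n=\chi_{n+1}+\chi_n+\chi_{n-1}$ for $n\ge1$. Thus
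$$\chi_0=2,\qquad\chi_1=w+1,\qquad\chi_{n+1}=w\chi_n-\chi_{n-1}.$$
Both of the stated expressions satisfy this recursion with these initial values. For the second one, note that $z_0+z_0^{-1}=-\sqrt5$.

\smallskip\noindent
(\ref{it:r3}) For small $z\in\CC$ the recursion gives
$$\sum_{n\ge0}\chi_nz^n=1+(1+z-z^2)(1-wz+z^2)^{-1}.$$
By Item~(\ref{it:r1}) the left hand side has trace $2$. Therefore
$$\tau\big((z+z^{-1}-w)^{-1}\big)=\frac{z}{1+z-z^2}.$$
The map $z\mapsto z+z^{-1}$ takes the punctured unit disc conformally onto $\CC\setminus[-2,2]$. The right hand side has one pole in the closed disc, a simple pole at $z_0$. Its value at $z=e^{-i\theta}$ is $(1+2i\sin\theta)^{-1}$. By the Stieltjes inversion formula, the distribution of $w$ consists of an atom at $-\sqrt5$ and the density $2\sin\theta/(\pi(1+4\sin^2\theta))$ at the point $2\cos\theta$. This is Eq.~(\ref{eq:density}).
\end{proof}

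On the span of the $\chi_{2n}$, the operator $T_\mu$ moves a peak at $\theta=\pi/2$ to the end points, where the density~(\ref{eq:density}) vanishes. It preserves the $L_2$-norm, so the peak has to become higher.

\begin{prop}\label{pp:parity}
For $2<p<\infty$ we have $\|T_\mu\|_p=\infty$.
\end{prop}

\begin{proof}
By Lemma~\ref{le:radial}, $\|\chi_n\|_\infty\le n+2$. So for $-1<\rho<1$ the series $Z_\rho=\sum_{n\ge1}\rho^n\chi_{2n}$ converges in $\call\FF_2$, and $T_\mu Z_{-\rho}=Z_\rho$. We have $Z_\rho=f_\rho(w)$, where $|f_\rho(-\sqrt5)|\le2$ and, by summing a geometric series,
\begin{equation}\label{eq:frho}
f_\rho(2\cos\theta)=2\,\mathrm{Re}\,\frac{\rho e^{2i\theta}}{1-\rho e^{2i\theta}}+\frac{2\rho\cos\theta}{|1-\rho e^{2i\theta}|^2}.
\end{equation}
Let $\rho=1-\delta$ with $0<\delta<1/2$ small.

Since $|1+\rho e^{2i\theta}|^2=\delta^2+4\rho\cos^2\theta$, Eq.~(\ref{eq:frho}) gives $|f_{-\rho}(2\cos\theta)|\le3|1+\rho e^{2i\theta}|^{-1}$. Hence
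$$\|Z_{-\rho}\|_p^p\le2^p+\frac{3^p}\pi\int_0^\pi(\delta^2+2\cos^2\theta)^{-p/2}\,d\theta\lesssim\delta^{1-p}.$$

For $0<\theta<\delta$ the number $|1-\rho e^{2i\theta}|^2=\delta^2+4\rho\sin^2\theta$ lies between $\delta^2$ and $5\delta^2$. So for these $\theta$, once $\delta$ is small enough,
$$f_\rho(2\cos\theta)\ge-\frac2\delta+\frac{2\rho\cos\delta}{5\delta^2}\ge\frac1{5\delta^2}.$$
The measure~(\ref{eq:density}) of $(0,\delta)$ is $\asymp\delta^3$. Thus $\|Z_\rho\|_p^p\gtrsim\delta^{3-2p}$, and $\|T_\mu\|_p^p\gtrsim\delta^{2-p}$. Now let $\delta\to0$.
\end{proof}

\subsection{Nonamenable subgroups of $\SL_2(\RR)$}\label{ss:pingpong}

Let $\iota$ be the automorphism of $\FF_2$ with $\iota(x)=x$ and $\iota(y)=y^{-1}$.

\begin{lemma}\label{le:pingpong}
Let $G$ be a subgroup of $\SL_2(\RR)$ which is nonamenable as a discrete group. Then there are $x,y\in G$ which generate a free group $\FF_2$ of rank two on which
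\begin{equation}\label{eq:product}
\sigma(g)\,\sigma(\iota(g))=\mu(g),\quad\forall\,g\in\FF_2.
\end{equation}
\end{lemma}

\begin{proof}
Let $G$ act on $\PP^1=\RR\cup\{\infty\}$ by M\"obius transformations. Elementary subgroups are virtually solvable, so $G$ is not elementary. By~\cite[Theorem 5.1.3]{Be}, it contains infinitely many hyperbolic elements no two of which have a common fixed point. Choose three of them, $h_0,h_1,h_2$, that do not fix $\infty$. Let $I,J\subset\RR$ be disjoint bounded open intervals around the attracting fixed points of $h_1$ and $h_2$. We may assume that $I$ lies to the left of $J$.

For large $k$ both fixed points of $h_1^kh_0h_1^{-k}$ lie in $I$, and both fixed points of $h_2^kh_0h_2^{-k}$ lie in $J$. Let $x$ and $y$ be sufficiently high powers of these two elements. Then
\begin{equation}\label{eq:pp}
x^j(\PP^1\setminus I)\subset I,\qquad y^j(\PP^1\setminus J)\subset J,\qquad\forall\,j\ne0.
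\end{equation}
Let $g=g_1\cdots g_n$ be an alternating product of $n\ge1$ syllables. By Eq.~(\ref{eq:pp}), the point $g\infty$ lies in $I$ or in $J$ according as $g_1$ is a power of $x$ or of $y$. In particular $c(g)\ne0$, and so $x,y$ are free generators.

If $c(g)$ and $c(h)$ are nonzero, then matrix multiplication gives
$$c(gh)=c(g)a(h)+d(g)c(h)=c(g)\,c(h)\,(h\infty-g^{-1}\infty).$$
Apply this to $g_j$ and $g_{j+1}\cdots g_n$ for $j<n$. If $g_j$ is a power of $x$, then $g_j^{-1}\infty\in I$ and $g_{j+1}\cdots g_n\infty\in J$, so the last factor is positive. If $g_j$ is a power of $y$, it is negative. Therefore
$$\sigma(g_1\cdots g_n)=(-1)^e\,\sigma(g_1)\cdots\sigma(g_n),$$
where $e$ is the number of $j<n$ for which $g_j$ is a power of $y$. The automorphism $\iota$ does not change $e$. It inverts $N(g)$ of the syllables and fixes the others, and $\sigma(g_j^{-1})=-\sigma(g_j)\ne0$. This proves Eq.~(\ref{eq:product}) for $g\ne1$. For $g=1$ both sides vanish.
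\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sign}(\ref{it:fourier}) for discrete $G$]
If $G$ is amenable, then $T_\sigma$ is bounded by Theorem~\ref{thm:sign}(\ref{it:schur}) and Theorem~\ref{thm:NR}. Otherwise take $\FF_2\subset G$ as in Lemma~\ref{le:pingpong} and let $m=\sigma|_{\FF_2}$. The inclusion $\call\FF_2\subset\call G$ preserves the trace, so $\|T_m\|_p\le\|T_\sigma\|_p$. Since $\iota$ induces a trace preserving automorphism of $\call\FF_2$, we have $\|T_{m\circ\iota}\|_p=\|T_m\|_p$. By Eq.~(\ref{eq:product}), $T_\mu=T_mT_{m\circ\iota}$. Hence $\|T_\sigma\|_p^2\ge\|T_\mu\|_p=\infty$ by Proposition~\ref{pp:parity}.
\end{proof}

\section{The Fourier multiplier on the Lie group $\SL_2(\RR)$}\label{sec:lie}

In this section $G=\SL_2(\RR)$ has its usual topology and $2<p<\infty$. We introduce test functions and bound their norms in Section~\ref{ss:upper}. We bound the norms of their images from below in Section~\ref{ss:lower}.

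\subsection{A family of odd functions}\label{ss:upper}

Let $k_\phi\in K=\mathrm{SO}(2)$ be the rotation by the angle $\phi$. Every element of $G$ is in a unique way a product $g_zk_\phi$, where $z=x+iy$ lies in the upper half plane and
$$g_z=\begin{pmatrix}y^{1/2}&xy^{-1/2}\\0&y^{-1/2}\end{pmatrix}.$$
We use the Haar measure $y^{-2}dx\,dy\,d\phi/2\pi$. An element $g\in G$ acts on $\RR^2=\CC$ by $\zeta\mapsto\gamma(g)\zeta+\eta(g)\bar\zeta$, where
$$\gamma=\tfrac12\big(a+d+i(c-b)\big),\qquad\eta=\tfrac12\big(a-d+i(c+b)\big).$$
Thus $|\gamma|^2-|\eta|^2=1$, $c=\mathrm{Im}(\gamma+\eta)$, and
\begin{equation}\label{eq:K}
\gamma(k_\phi gk_\psi)=e^{i(\phi+\psi)}\gamma(g),\qquad\eta(k_\phi gk_\psi)=e^{i(\phi-\psi)}\eta(g).
\end{equation}
A direct computation gives
\begin{equation}\label{eq:gamma}
\gamma(g_z^{-1}g_{z'})=\frac{y+y'+i(x-x')}{2\sqrt{yy'}}.
\end{equation}
For $0<\delta<1$ put
$$f_\delta=i\,\gamma^{-1}|\gamma|^{-\delta},\qquad F_\delta=|f_\delta|=|\gamma|^{-1-\delta}.$$

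\begin{lemma}\label{le:upper}
The operator $\lambda(f_\delta)$ lies in $L_2\cap L_\infty$, and $\|\lambda(f_\delta)\|_p\lesssim\delta^{-1+1/p}$.
\end{lemma}

\begin{proof}
We have $|\gamma(g_z)|=\cosh(r/2)$, where $r$ is the hyperbolic distance from $i$ to $z$. So
$$\|f_\delta\|_2^2=2\pi\int_0^\infty\cosh(r/2)^{-2-2\delta}\sinh r\,dr=4\pi/\delta.$$
Since $\|\cdot\|_p\le\|\cdot\|_2^{2/p}\|\cdot\|_\infty^{1-2/p}$, it remains to prove $\|\lambda(f_\delta)\|_\infty\lesssim1/\delta$.

Put $q_\delta(t)=(1+it)^{-1}|1+it|^{-\delta}$. We first check that the Fourier transform of this integrable function is bounded uniformly in $\delta$. Its real part has $L_1$-norm at most $\pi$. Its imaginary part is $-Q$, where $Q(t)=t(1+t^2)^{-1-\delta/2}$ is odd, is decreasing on $[1,\infty)$, and satisfies $0\le Q(t)\le\min(1,1/t)$ for $t>0$. For $s>0$ split the integral $\int_0^\infty Q(t)\sin(st)\,dt$ at $1$ and at $R=\max(1,1/s)$. Each of the first two parts is at most $1$ in modulus. By the second mean value theorem the third is at most $2Q(R)/s\le2$. Hence the Fourier transform of $q_\delta$ is bounded by $\pi+8$.

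By inversion in $G$, the operator $\lambda(f_\delta)$ is unitarily equivalent to the integral operator with kernel $f_\delta(g^{-1}h)$. By Eqs.~(\ref{eq:K}) and (\ref{eq:gamma}), this is the tensor product of a rank one projection on $L_2(K)$ with the operator on $L_2(y^{-2}dx\,dy)$ whose kernel is
$$i\,\frac{(4yy')^{(1+\delta)/2}}{(y+y')^{1+\delta}}\;q_\delta\Big(\frac{x-x'}{y+y'}\Big).$$
For fixed $y,y'$ this is a convolution operator on $L_2(dx)$ of norm at most
$$(\pi+8)\frac{(4yy')^{(1+\delta)/2}}{(y+y')^{\delta}}=2(\pi+8)\sqrt{yy'}\,\cosh\Big(\frac12\log\frac y{y'}\Big)^{-\delta}.$$
So it suffices to bound the operator on $L_2(y^{-2}dy)$ with this scalar kernel. Multiplication by $y^{-1/2}$ and the substitution $y=e^t$ turn it into convolution on $L_2(\RR)$ with $2(\pi+8)\cosh(t/2)^{-\delta}$. Finally, $\int_\RR\cosh(t/2)^{-\delta}dt\le8/\delta$.
\end{proof}

\subsection{Comparison with spherical functions}\label{ss:lower}

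We use the spherical Plancherel theorem for the hyperbolic plane~\cite{He} in the following form. Let $F\in L_2(G)$ be real and $K$-biinvariant, and suppose that the integral
$$\widehat F(s)=\int F(g_z)\,y^{\frac12+is}\,\frac{dx\,dy}{y^2},\qquad s\ge0,$$
converges absolutely. Then $\lambda(F)$ is bounded and self-adjoint. Away from $0$, its distribution with respect to $\tau$ is the distribution of $\widehat F$ with respect to $(2\pi)^{-1}s\tanh(\pi s)\,ds$ on $(0,\infty)$.

\begin{lemma}\label{le:spherical}
The operator $B_\delta=\lambda(F_\delta)$ is bounded and positive. For $q>3/2$ we have $\tau(B_\delta^q)\asymp\delta^{3-2q}$.
\end{lemma}

\begin{proof}
We have $F_\delta(g_z)=(4y)^{(1+\delta)/2}(x^2+(1+y)^2)^{-(1+\delta)/2}$. Integration in $x$ and then in $y$ gives two absolutely convergent beta integrals. With the duplication formula we obtain the classical formula for the Berezin transform:
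$$\widehat F_\delta(s)=2^{1+\delta}\,\frac{\Gamma(\frac12)\Gamma(\frac\delta2)}{\Gamma(\frac{1+\delta}2)}\cdot\frac{|\Gamma(\frac\delta2+is)|^2}{\Gamma(\delta)}=4\pi\,\frac{|\Gamma(\frac\delta2+is)|^2}{\Gamma(\frac{1+\delta}2)^2}>0.$$
Uniformly in $\delta$, this is $\asymp(\delta^2+s^2)^{-1}$ for $s\le1$ and $\lesssim e^{-s}$ for $s\ge1$. Hence
$$\tau(B_\delta^q)\asymp\int_0^1(\delta^2+s^2)^{-q}s^2\,ds\asymp\delta^{3-2q}.\qedhere$$
\end{proof}

\begin{lemma}\label{le:average}
For every $g\in G$, the average of $(\sigma f_\delta)(k_\phi gk_\psi)$ over $\phi$ and $\psi$ is real and is at least $4\pi^{-2}F_\delta(g)$.
\end{lemma}

\begin{proof}
Put $\rho=|\eta(g)/\gamma(g)|<1$. The pair $(\phi+\psi,\phi-\psi)$ is uniformly distributed on the torus. So by Eq.~(\ref{eq:K}) the average equals
$$F_\delta(g)\int_0^{2\pi}\!\!\int_0^{2\pi}\sgn(\sin s+\rho\sin t)\,(\sin s+i\cos s)\,\frac{ds}{2\pi}\,\frac{dt}{2\pi}.$$
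The term with $\cos s$ vanishes by the symmetry $s\mapsto\pi-s$. The remaining inner integral equals $\frac2\pi(1-\rho^2\sin^2t)^{1/2}$, which is at least $\frac2\pi|\cos t|$. The mean of $|\cos t|$ is $2/\pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sign}(\ref{it:fourier}) for the Lie group]
The group $G$ is not amenable, and we have to show that $\|T_\sigma\|_p=\infty$. We have $B_\delta^2=\lambda(W)$, where $W=F_\delta*F_\delta\in L_2(G)$ is nonnegative and $K$-biinvariant. By the Plancherel identity and Lemmas~\ref{le:average} and \ref{le:spherical},
$$\tau\big(\lambda(\sigma f_\delta)B_\delta^2\big)=\int_G\sigma f_\delta W\ \ge\ \frac4{\pi^2}\int_GF_\delta W=\frac4{\pi^2}\,\tau(B_\delta^3)\gtrsim\delta^{-3}.$$
Lemma~\ref{le:spherical} with $q=2p'$ gives $\|B_\delta^2\|_{p'}\lesssim\delta^{-1-3/p}$. So $\|\lambda(\sigma f_\delta)\|_p\gtrsim\delta^{-2+3/p}$ by H\"older's inequality. Together with Lemma~\ref{le:upper} this yields $\|T_\sigma\|_p\gtrsim\delta^{-1+2/p}$, which tends to infinity as $\delta\to0$.
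\end{proof}

\section{Transference and amenability}\label{sec:trans}

We treat $\SL_2(\RR)$ and groups with free subgroups in Section~\ref{ss:free}, and torsion groups in Section~\ref{ss:torsion}.

\subsection{Groups with free subgroups}\label{ss:free}

\begin{lemma}\label{le:extend}
Let $H$ be a subgroup of a discrete group $G$, and let $\tilde m$ be the extension by zero of $m\in\ell_\infty(H)$. Then $\|S_{\tilde m}\|_{\cb,p}\le\|S_m\|_{\cb,p}$ and $\|T_{\tilde m}\|_p\ge\|T_m\|_p$.
\end{lemma}

\begin{proof}
The map $S_{\tilde m}$ is the completely contractive projection onto the diagonal blocks given by the cosets $Hg$, followed by $S_m$ in each block. The map $T_{\tilde m}$ restricts to $T_m$ on $\call H$.
\end{proof}

The next statement contains Theorem~\ref{thm:main}(\ref{it:free}) and (\ref{it:lie}). Its second part shows that the failure persists for very regular symbols.

\begin{theorem}\label{thm:free}
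Let $G$ be a discrete group containing $\FF_2$, or the Lie group $\SL_2(\RR)$.
\begin{enumerate}
\item\label{it:set} There is an open set $\Lambda\subset G$ such that $\|S_{1_\Lambda}\|_{\cb,p}<\infty$ and $\|T_{1_\Lambda}\|_p=\infty$ for all $p\in(1,\infty)\setminus\{2\}$.
\item\label{it:compact} There are compactly supported functions $m_k$ in the Fourier algebra of $G$ such that $\|S_{m_k}\|_{\cb,p}\le3p^*$ and $\|T_{m_k}\|_p\to\infty$ for all $p\in(1,\infty)\setminus\{2\}$.
\end{enumerate}
\end{theorem}

\begin{proof}
In the discrete case Lemma~\ref{le:extend} allows us to take $G=\FF_2$, which we embed in $\SL_2(\ZZ)$. So Theorem~\ref{thm:sign} applies in both cases.

\smallskip\noindent
(\ref{it:set}) Let $\Lambda=\{g\in G: c(g)>0\}$. Then $1_\Lambda=(\sigma+\sigma^2)/2$, so $S_{1_\Lambda}$ is completely bounded. On the other hand $\sigma(g)=1_\Lambda(g)-1_\Lambda(g^{-1})$, that is, $T_\sigma z=T_{1_\Lambda}z-(T_{1_\Lambda}z^*)^*$. Hence $2\|T_{1_\Lambda}\|_p\ge\|T_\sigma\|_p=\infty$.

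\smallskip\noindent
(\ref{it:compact}) By De Canni\`ere and Haagerup~\cite{DH}, on both groups there are compactly supported $\varphi_k$ in the Fourier algebra which tend to $1$ uniformly on compact sets and satisfy $\|S_{\varphi_k}\|_{\cb,\infty}\le1$. By duality and interpolation, $\|S_{\varphi_k}\|_{\cb,p}\le1$ for all $p$.

On $\FF_2$ put $m_k=\varphi_k\sigma$. On $\SL_2(\RR)$ put $m_k=\varphi_k\cdot(\psi_k*\sigma)$, where the $\psi_k$ are smooth probability densities with supports shrinking to $1$. This function is in the Fourier algebra because $\psi_k*\sigma$ is smooth. A left translation of the symbol does not change the norm of a Herz--Schur multiplier, so $\|S_{m_k}\|_{\cb,p}\le3p^*$ in both cases.

We have $|m_k|\le1$ and $m_k\to\sigma$ almost everywhere. Thus $T_{m_k}z\to T_\sigma z$ in $L_2$, and so $\|T_\sigma z\|_p\le\liminf\|T_{m_k}z\|_p$ for $z\in L_2\cap L_p$. It follows that $\liminf\|T_{m_k}\|_p\ge\|T_\sigma\|_p=\infty$.
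\end{proof}

\begin{coro}\label{co:linear}
Let $G$ be a group of invertible $n\times n$ matrices over a field, with the discrete topology, and let $p\in(1,\infty)\setminus\{2\}$. The following are equivalent.
\begin{enumerate}
\item $G$ is amenable.
\item $\|S_m\|_{\cb,p}=\|T_m\|_{\cb,p}$ for all $m\in\ell_\infty(G)$.
\item $G$ has transference at $p$.
\end{enumerate}
\end{coro}

\begin{proof}
Item (i) implies (ii) by Theorem~\ref{thm:NR}, and (ii) clearly implies (iii). If $G$ is not amenable, then it has a finitely generated subgroup that is not virtually solvable. This subgroup contains $\FF_2$ by the Tits alternative~\cite{Ti}. So (iii) fails by Theorem~\ref{thm:free}.
\end{proof}

\subsection{Torsion groups}\label{ss:torsion}

We now replace free subgroups by random forests. This idea was used for Dixmier's unitarizability problem by Epstein and Monod~\cite{EM} and by Osin~\cite{Os}.

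For a surjective homomorphism $\pi:\FF_2\to G$, the Cayley graph of $G$ has an edge labelled $s$ from $h$ to $\pi(s)h$ for each $h\in G$ and $s\in\{x,y\}$. A path from $h$ to $g$ has a label $w\in\FF_2$, with $g=\pi(w)h$.

\begin{lemma}\label{le:forest}
Let $\pi_j:\FF_2\to G_j$ be surjective homomorphisms. Suppose that the Cayley graph of $G_j$ has a random spanning forest which contains each edge with probability at least $1-\vep_j$, where $\vep_j\to0$. Let $m$ be a finitely supported function on $\FF_2$ and let $m^{(j)}(g)=\sum_{\pi_j(w)=g}m(w)$. Then for $1<p<\infty$,
$$\liminf_j\|T_{m^{(j)}}\|_p\ge\|T_m\|_p,\qquad\limsup_j\|S_{m^{(j)}}\|_{\cb,p}\le\|S_m\|_{\cb,p}.$$
\end{lemma}

\begin{proof}
A forest omits an edge of every cycle, so a cycle of length $L$ satisfies $L\vep_j\ge1$. Hence $\pi_j$ is injective on any given finite subset of $\FF_2$ when $j$ is large.

Let $z$ be in the group algebra $\CC\FF_2$. For large $j$ we have $T_{m^{(j)}}\pi_j(z)=\pi_j(T_mz)$. The operators $\pi_j(z^*z)$ are uniformly bounded, and each of their moments is eventually equal to that of $z^*z$. So $\|\pi_j(z)\|_p\to\|z\|_p$, and the same holds for $T_mz$. Since $T_m$ is bounded and $\CC\FF_2$ is dense in $L_p$, the first inequality follows.

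Let $m$ be supported on the set $D$ of words of length at most $R$, and take $j$ such that $\pi_j$ is injective on $D$. Let $F$ be a spanning forest. If $g$ and $h$ lie in the same tree of $F$, put $k_F(g,h)=m(w)$, where $w$ is the label of the path in $F$ from $h$ to $g$. Otherwise put $k_F(g,h)=0$. Every tree of $F$ lifts injectively, with its labels, to the Cayley graph of $\FF_2$. So $k_F$ is block diagonal, and each block is a restriction of the symbol of $S_m$. Therefore the Schur multiplier with symbol $k_F$ has completely bounded norm at most $\|S_m\|_{\cb,p}$. The same is true for the expectation $k$ of $k_F$.

Both $k(g,h)$ and $m^{(j)}(gh^{-1})$ vanish unless $gh^{-1}=\pi_j(w)$ for some $w\in D$, which is then unique. In that case $k_F(g,h)$ equals $m(w)$ if the reduced path from $h$ with label $w$ lies in $F$, and equals $0$ otherwise. Hence
$$|k(g,h)-m^{(j)}(gh^{-1})|\le R\,\vep_j\,|m(w)|.$$
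A symbol supported on a single diagonal $\{gh^{-1}=\pi_j(w)\}$ has completely bounded norm at most the supremum of its modulus. Summing over $w\in D$, we obtain
$$\|S_{m^{(j)}}\|_{\cb,p}\le\|S_m\|_{\cb,p}+R\,\vep_j\sum_w|m(w)|.\qedhere$$
\end{proof}

We need two known facts about the first $\ell^2$-Betti number $b_1^{(2)}$.
\begin{enumerate}
\item[(a)] For every $\vep>0$ there is an infinite torsion group $G$ with two generators and $b_1^{(2)}(G)\ge1-\vep$ (Osin~\cite{Os}; see also~\cite{LO}).
\item[(b)] The free uniform spanning forest of a Cayley graph of an infinite finitely generated group $G$ has a $G$-invariant law, and the expected degree of a vertex in it is $2+2b_1^{(2)}(G)$ (Lyons~\cite{Ly}).
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:main}(\ref{it:torsion})]
By (a), choose infinite torsion quotients $G_j$ of $\FF_2$ with $b_1^{(2)}(G_j)\ge1-1/j$. In the forest of (b), the probability that an edge is present depends only on its label, and the probabilities for the two labels add up to $1+b_1^{(2)}(G_j)$. So each of them is at least $1-1/j$, and Lemma~\ref{le:forest} applies.

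Let $G=\bigoplus_jG_j$, which is a countable torsion group, and fix $p\in(1,\infty)\setminus\{2\}$. Take the finitely supported functions $m_k$ on $\FF_2$ from Theorem~\ref{thm:free}(\ref{it:compact}). For each $k$, pass to $m_k^{(j)}$ with $j$ large and extend by zero. By Lemmas~\ref{le:forest} and \ref{le:extend} we obtain functions $n_k$ on $G$ with
$$\|S_{n_k}\|_{\cb,p}\le3p^*+1,\qquad\|T_{n_k}\|_p\ge\|T_{m_k}\|_p-1\longrightarrow\infty.$$
The symbols with $\|S_m\|_{\cb,p}<\infty$ and those with $\|T_m\|_p<\infty$ form two Banach spaces, both continuously contained in $\ell_\infty(G)$. If $G$ had transference at $p$, the first space would be contained in the second, and the inclusion would be bounded by the closed graph theorem. The functions $n_k$ show that it is not.
\end{proof}

\begin{remark}
Our arguments do not decide whether every nonamenable group fails to have transference. In particular they do not cover the Lie groups $\SL_n(\RR)$ with $n\ge3$, although Theorem~\ref{thm:free} covers all their lattices.
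\end{remark}

\end{document}
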